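\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm,a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\D}{\mathcal D}
\newcommand{\dd}{\mathsf d}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{On the well-posedness of the vortex-wave system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vortex-wave system couples finitely many point vortices to a planar ideal fluid with vorticity in $L^1\cap L^\infty$. We show that its solutions are unique and depend continuously on the data as long as the vortices do not collide. Near the vortices the vorticity is only assumed to be bounded. In particular, the system is globally well-posed in the sense of Hadamard when the circulations have one sign. This answers the uniqueness question left open by Marchioro and Pulvirenti in 1991.

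The proof resembles a scheme of Guo, Yang and Zhang, in which a uniform tail bound in a weighted norm is combined with a difference estimate in Lagrangian coordinates. The main new fact concerns the coefficient that couples the shear of a vortex to the rest of the flow. Along every trajectory it is the time derivative of a BMO function, whose norm is logarithmic in the truncation scale however strong the shear is.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Cauchy problem for $N\geq1$ point vortices $z_1,\dots,z_N$, with fixed circulations $\gamma_j\neq0$, moving in a planar ideal fluid of vorticity $\omega$:
\begin{equation}\label{VW}
\left\{
\begin{aligned}
&\p_t\omega+\operatorname{div}(u\omega)=0,\qquad u=v+\sum_j\gamma_jK(\cdot-z_j),\qquad v=K*\omega,\\
&\dot z_j=v(t,z_j)+\sum_{i\neq j}\gamma_iK(z_j-z_i),\\
&\omega(0)=\omega_0,\qquad z_j(0)=z_j^0 .
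\end{aligned}
\right.
\end{equation}
Here $K(x)=x^\perp/(2\pi|x|^2)$ is the Biot--Savart kernel. System \eqref{VW} is known as the vortex-wave system \cite{MP91}. It arises as a limit of Euler flows with concentrated vorticity \cite{Bj11}, and as the limit of a small light body immersed in an ideal fluid \cite{GLS16}. We work in the Yudovich class.

\begin{definition}[Solutions]\label{def}
A solution on $[0,T]$ consists of a function $\omega\in L^\infty(0,T;L^1\cap L^\infty(\R^2))$, weakly continuous in time, and curves $z_j\in C^1([0,T];\R^2)$, pairwise distinct at each time, that satisfy \eqref{VW}. The first equation is understood in the sense of distributions.
\end{definition}

Without point vortices, well-posedness in this class is Yudovich's theorem \cite{Yu63}. Marchioro and Pulvirenti \cite{MP91} proved that if the $\gamma_j$ have the same sign, then every $\omega_0\in L^1\cap L^\infty$ and all distinct $z_j^0$ give rise to a global solution. They left uniqueness open.

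Starovoitov \cite{St94} obtained uniqueness for Lipschitz vorticities under a flatness condition at the vortex. Lacave and Miot \cite{LM09} proved it for one vortex when $\omega_0$ is compactly supported and constant near the vortex. The same type of assumption appears in the work of Cobb, Donati and Godard-Cadillac \cite{CDG25} on the SQG analogue. The closest work is the recent preprint of Meyer \cite{Me26}, which gives a uniqueness theorem allowing non-constant vorticity near the vortex. We have not had access to its precise hypotheses, and we use nothing from it. As far as we know, the problem for general bounded vorticity has remained open. We solve it here.

\begin{theorem}[Well-posedness]\label{main}
Let $\omega_0\in L^1\cap L^\infty(\R^2)$, let $z_1^0,\dots,z_N^0$ be distinct, and let $T>0$.
\begin{itemize}
\item[(i)] {\rm(Uniqueness)} System \eqref{VW} has at most one solution $(\omega,z)$ on $[0,T]$.
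\item[(ii)] {\rm(Continuity)} Let $(\omega,z)$ and $(\omega^n,z^n)$ be solutions on $[0,T]$ such that $\sup_n\|\omega_0^n\|_{L^\infty}<\infty$, $\omega_0^n\to\omega_0$ in $L^1$, and $z^n(0)\to z(0)$. Then $z^n\to z$ uniformly, and $\omega^n\to\omega$ in $C([0,T];L^p)$ for $1\leq p<\infty$.
\end{itemize}
\end{theorem}

\begin{rem}
Together with the existence theorem of \cite{MP91}, this gives global well-posedness in the sense of Hadamard when the $\gamma_j$ have one sign, and in particular when $N=1$. For arbitrary signs the theorem applies up to the first collision. We do not treat unbounded vorticity or domains with boundary.
\end{rem}

There are two classical proofs of Yudovich's theorem, and both fail near a point vortex.

{\bf Eulerian energy method.} The $L^2$ estimate for the difference of two velocities \cite{Yu63} requires $\|\nabla u\|_{L^p}\les p$. Here $|\nabla u|\approx r^{-2}$ at distance $r$ from a vortex. If the vorticity is constant near the vortex, the difference is harmonic there and the singularity is harmless \cite{LM09}.

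{\bf Lagrangian method.} One may instead compare particle trajectories \cite{MP94}. Smooth the kernel at a scale $\delta$, so that the Lipschitz constant of $v$ is of order $\La=\log(1/\delta)$. If perturbations grow at most like $e^{C\La t}$, then the smoothing error, which is a power of $\delta$, remains small for a short time. In the variables $y=\log r$ and $\theta$, a vortex is a shear of strength $\Om=r^{-2}$. A perturbation $(\eta,h)$ of $(y,\theta)$ satisfies, to leading order,
\[
\dot h=-2\Om\eta,\qquad \dot\eta=c(t)h,\qquad |c|\les\La .
\]
These bounds allow the growth rate $(\Om\La)^{1/2}$, which is unbounded as $r\to0$.

Our approach resembles the proof by Guo, Yang and Zhang \cite{GYZ24} that the solution map of the compressible Navier--Stokes equations is continuous in critical spaces. They make the high frequencies uniformly small by means of slowly varying weights, the frequency envelopes of Tao \cite{Tao04}. They then control the remaining frequencies by a difference estimate in Lagrangian coordinates, based on \cite{Da14}, where the Eulerian estimate is unavailable. Our proof has a similar outline, although we use none of their estimates. For us the dyadic annulus $r\approx2^{-n}$ rotates with frequency $4^n$, and the weight is a power of $r$. The exponent is chosen so that the coupling between distant annuli is summable in both directions. The proof of uniqueness has three steps.

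{\bf Step 1.} A uniform tail estimate. Removing the scales below $\delta$ produces an error $O(\delta^{1/2})$ in the weighted norm.

{\bf Step 2.} A Lagrangian difference estimate near each vortex. Perturbations of the truncated flow grow at most like $e^{C\La t}$ in the weighted norms, uniformly in $\Om$.

{\bf Step 3.} Difference estimates for the remaining particles and for the vortices, which close the argument.

Step 2 is the heart of the paper. We show that $\Om c=\dot\beta$ with $\|\beta\|_{BMO}\les\La$. The reason is that the shear sweeps particles past each other, and the effect of one encounter nearly integrates to zero. This is a Lagrangian form of the Orr mechanism \cite{Orr07}, which also underlies the work of Ionescu and Jia \cite{IJ22} on Gevrey perturbations of a point vortex. Estimating the error of an encounter by its absolute value would lose a factor $\log\Om$, which we cannot afford. A Wronskian identity removes this loss; see \eqref{cancel}.

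Section \ref{aux} introduces the truncated flow and proves the estimates for encounters. Section \ref{proof} proves Theorem \ref{main}. The appendix recalls why every solution is Lagrangian.

\section{Auxiliary results}\label{aux}

Throughout, $\delta>0$ is small, $\La=\log(1/\delta)$ and $M=\|\omega_0\|_{L^1}+\|\omega_0\|_{L^\infty}$. The constants in $\les$, $\approx$ and $O(\cdot)$ may depend on $M$, $N$, the $\gamma_j$, and a lower bound for the distances between the vortices. They never depend on $\delta$. A dot denotes a time derivative, and a prime refers to a second particle.

For $f\in L^2(\R)$ let
\[
\mathcal Hf(s)=\sup_{0<\alpha<\alpha'}\Big|\int_{\alpha<|t|<\alpha'}f(s+t)\frac{dt}t\Big|+\sup_{\alpha>0}\frac1\alpha\int_{|t|<\alpha}|f(s+t)|\,dt .
\]
This is the sum of the maximal Hilbert transform and the Hardy--Littlewood maximal function, so it is bounded on $L^2(\R)$ \cite[Chapters I and II]{Stein}. For an interval $J$ of length $\sigma$ and $g\in H^1(J)$, put
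\[
\|g\|_J=\sup_J|g|+\sigma^{1/2}\|\dot g\|_{L^2(J)},\qquad
g^*=\|g\|_J+\sigma\,\mathcal H(\one_J\dot g),\qquad \dd(s)=\operatorname{dist}(s,\p J).
\]

\begin{lemma}\label{star}
We have $\int_J(g^*)^2\les\sigma\|g\|_J^2$, $\|g_1g_2\|_J\leq\|g_1\|_J\|g_2\|_J$, and $(g_1g_2)^*\les g_1^*g_2^*$ on $J$.
\end{lemma}

\begin{proof}
The first two bounds are immediate. For the third, use
\[
\mathcal H(\one_J\dot g_1g_2)(s)\leq\sup_J|g_2|\;\mathcal H(\one_J\dot g_1)(s)+\int_J|\dot g_1(t)|\frac{|g_2(t)-g_2(s)|}{|t-s|}\,dt .
\]
By Hardy's inequality the last integral is at most $2\|\dot g_1\|_{L^2}\|\dot g_2\|_{L^2}$.
\end{proof}

\subsection*{The truncated flow}
In the rest of this section there is one vortex, of circulation $2\pi$, and we work in its frame. Write
\[
x=e^w,\qquad w=y+i\theta,\qquad \Om=e^{-2y},
\]
and identify $w$ with $(y,\theta)$. Then $\Om\,dx=dw$. The symbols $\nabla$ and $\nabla^\perp=(-\p_\theta,\p_y)$ refer to $w$. A stream function $\psi$ moves particles by $\dot w=\Om\nabla^\perp\psi$, so the vortex contributes $\Om e_\theta$, where $e_\theta=(0,1)$. A unit vorticity at $x'$ induces the relative velocity $K(x-x')-K(-x')$. Its stream function is $\frac1{2\pi}G(w-w')$, where
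\[
G(w)=\log|e^w-1|+\operatorname{Re}e^w .
\]

Fix a smooth $\varphi(y)$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Fix a smooth $\chi(\theta)$ supported in $[-5,5]$ with $\sum_n\chi(\theta+2\pi n)=1$. Put $|w|_\delta=(|w|^2+\delta^2)^{1/2}$ and
\begin{gather*}
\Gamma=\varphi(y)\chi(\theta)\big(\log|w|_\delta+G(w)-\log|w|\big),\qquad G^\sharp=\sum_n\Gamma(\cdot+2\pi in),\\
G^\flat=(1-\varphi(y))G,\qquad G_\delta=G^\sharp+G^\flat .
\end{gather*}
The function $\Gamma$ is smooth and supported in $Q=\{|y|\leq1,\ |\theta|\leq5\}$. On the cylinder $\R\times(\R/2\pi\mathbb Z)$ we have
\begin{equation}\label{kernel}
\|\nabla(G-G_\delta)\|_{L^1}\les\delta,\quad \|\nabla G^\sharp\|_{L^1}\les1,\quad \|\nabla^2G^\sharp\|_{L^1}\les\La,\quad
|\nabla^jG^\flat|\les\min(e^{2y},e^y)
\end{equation}
for $0\leq j\leq3$.

We also allow an external field $b^e=\nabla_x^\perp\psi^e$. We assume that $\psi^e$ is smooth in $x$, that it and its $x$-derivatives are Lipschitz in $t$, that it is supported in $|x|\leq1$, and that
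\begin{equation}\label{ext}
\psi^e(t,0)=0,\qquad |b^e|\les|x|,\qquad|\nabla_xb^e|\les\La,\qquad|\p_tb^e|\les\La|x| .
\end{equation}
Consequently, for $f\in\{\psi^e,\p_y\psi^e,\p_\theta\psi^e\}$,
\begin{equation}\label{ext2}
|\Om f|\les1,\qquad|\nabla(\Om f)|+|\p_t(\Om f)|\les\La .
\end{equation}

Let $E\subset\R^2$ be a set of labels. We call $Z=(y,\theta)\in L^\infty(E;\R^2)$ an \emph{admissible state} if $-2\La\leq y\leq0$ and $a\mapsto e^{Z(a)}$ is injective and preserves area. The \emph{truncated system} is
\begin{equation}\label{trunc}
\dot Z_a=\Om e_\theta+V(t,Z_a),\qquad V=\Om\nabla^\perp\psi,\qquad
\psi(t,w)=\psi^e+\frac1{2\pi}\int_EG_\delta(w-Z_{a'})\,\omega_0(a')\,da' .
\end{equation}
This is an ordinary differential equation in $L^\infty(E;\R^2)$ whose right side is smooth in $Z$. A solution that starts from an admissible state is called a \emph{truncated flow}.

A \emph{trajectory} is any integral curve of $\Om e_\theta+V$ in $\R^2$, labelled or not, with the angle lifted to $\R$. For two trajectories we write $Y=y-y'$, so that $\Om'=e^{2Y}\Om$. The flow of $\Om e_\theta+V$ preserves the area $e^{2y}dw$. We denote by $dZ'$ the resulting measure on the set of trajectories.

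\begin{lemma}\label{basic}
A truncated flow exists on $[0,1]$. On this interval $-C\La\leq y_a\leq C$ for $a\in E$, and $|V|+|\nabla V|\les\La$ on $\R^2$. Moreover, for any function $\phi\geq0$ on the cylinder,
\begin{equation}\label{schur}
\iint_{E\times E}\sqrt{\Om\Om'}\,\phi(Z_a-Z_{a'})|f_1(a)f_2(a')|\,da\,da'\leq\|\phi\|_{L^1}\|f_1\|_{L^2}\|f_2\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Area is preserved, so $\Om'da'=dw'$ and $\Om\,da'=e^{-2Y}dw'$. By \eqref{kernel}, $e^{-2Y}|\nabla^jG^\flat|\les\min(1,e^{-Y})$. The $dw'$-measure of the set of labelled particles with $y'\geq y$ is $\les1+\max(0,-y)$, because $|E|\leq\pi$. Hence $|V|\les1+\max(0,-y)$. This gives the bounds on $y_a$ and existence on $[0,1]$.

The labelled particles therefore occupy a set of $dw'$-measure $O(\La)$. The bounds on $V$ and $\nabla V$ now follow from \eqref{kernel} and \eqref{ext2}. Finally, \eqref{schur} follows from the Cauchy--Schwarz inequality, since $\int\phi(Z_a-Z_{a'})\Om'da'\leq\|\phi\|_{L^1}$, and symmetrically in $a$.
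\end{proof}

The main result of this section is the following. Estimating the integrands by their absolute values would cost an extra factor $\Om|J|$.

\begin{prop}\label{osc}
There is $\tau\approx\La^{-1}$ such that the following holds for every truncated flow and every interval $J\subset[0,1]$ with $|J|\leq\tau$. Let $\mathcal G\in\{G_\delta,\p_\theta G_\delta,\p_yG^\flat\}$ and $f\in\{\psi^e,\p_y\psi^e,\p_\theta\psi^e\}$.

{\rm(1)} For every trajectory $Z$ and every $g\in H_0^1(J)$,
\[
\Big|\int_J\Om^2\,\p_\theta f(s,Z)\,g\,ds\Big|+\int_E\Big|\int_J\Om^2\,\p_\theta\mathcal G(Z-Z_{a'})\,g\,ds\Big|\,da'\les\La\|g\|_J .
\]

{\rm(2)} Let $g_1,g_2\in L^2(E;H^1(J))$ be such that $g_1(a)g_2(a')\in H_0^1(J)$ for all $a,a'$. Then
\[
\iint_{E\times E}\Big|\int_J\Om^2e^{3Y/2}\,\p_\theta\mathcal G(Z_a-Z_{a'})\,g_1(a)g_2(a')\,ds\Big|\,da\,da'
\les\La\,\big\|\|g_1\|_J\big\|_{L^2(E)}\big\|\|g_2\|_J\big\|_{L^2(E)} .
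\]
\end{prop}

We prove this by induction on the length of $J$. Let $\kappa>0$ be a small constant, and let $\sigma=|J|$. We take $\kappa$ so small that, when $\La\sigma\leq\kappa$, the coordinate $y$ varies by at most $1/10$ on $J$ along any trajectory. Write $f_I$ for the mean of $f$ over $I$. The induction hypothesis is used in the following form.

\medskip
\noindent{\bf(H)} \emph{There is $\mu\geq\La$ with $\mu\sigma\leq\kappa$ such that, along every trajectory, both $f=\Om$ and any primitive $f$ of $\Om\,\p_\theta V^y$ satisfy}
\[
\|f-f_I\|_{L^2(I)}\leq\mu|I|^{1/2}\qquad\text{\emph{for all intervals }}I\subset J .
\]

\noindent The constants in the next three lemmas do not depend on $\mu$.

\subsection*{Encounters}
We first describe the relative angle of two particles that pass each other.

\begin{lemma}\label{twist}
Assume {\rm(H)} and let $A\geq1/\sigma$. Let $Z\neq Z'$ be trajectories with $\theta(s_0)=\theta'(s_0)$ for some $s_0\in J$, and with $\Om(s_0),\Om'(s_0)\in[e^{-10}A,e^{10}A]$. Put $W=\Om(s_0)-\Om'(s_0)$. Then, for $s_0+s\in J$,
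\begin{equation}\label{q1}
(\theta-\theta')(s_0+s)=Ws\,(1+q(s)),\qquad|q|\leq\tfrac12,\qquad|q(s)|\les\mu(|s|+A^{-1}),
\end{equation}
and
\begin{equation}\label{q2}
\Big|\int_{\alpha<|s|<\alpha'}\frac{q(s)}{s^2}\,ds\Big|\les\mu\Big(1+\frac1{A\alpha}\Big)\qquad\text{for }0<\alpha<\alpha'\leq\dd(s_0).
\end{equation}
\end{lemma}

\begin{proof}
Translate time so that $s_0=0$. Consider any trajectory with $\Om(0)\in[e^{-10}A,e^{10}A]$. Let $\beta$ be the primitive of $\Om\,\p_\theta V^y$ along it with $\beta_J=0$. Both $f=\beta$ and $f=\Om$ have Lipschitz constant $O(A\La)$, and we claim that
\begin{equation}\label{window}
|f(s)-f_I|\les\mu(1+A|I|)^{1/2}\qquad(s\in I\subset J).
\end{equation}
If $A|I|\leq1$, this follows from the Lipschitz bound. Otherwise, compare $f(s)$ with its mean over a subinterval of length $1/A$ containing $s$, and use (H).

A variation $(\eta,h)$ of $(y,\theta)$ along the trajectory solves
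\[
\dot\eta=\p_yV^y\,\eta+\p_\theta V^y\,h,\qquad\dot h=-2\Om(1+\epsilon_1)\eta+\p_\theta V^\theta\,h,\qquad|\epsilon_1|\les\La/A .
\]
As for Sturm--Liouville equations with distributional potentials \cite{SS99}, we introduce the quasi-derivative $p=\Om\eta-\beta h$. By \eqref{window}, $|\epsilon_1\beta|\les\mu\La\sigma(A\sigma)^{-1/2}\les\mu$. Therefore
\[
\dot h=-2\beta h+O(\mu|h|+|p|),\qquad|\dot p|\les(|\beta|+\mu)^2|h|+(|\beta|+\mu)|p| .
\]
By (H), $\int_J\mu^{-1}(|\beta|+\mu)^2\les\kappa$. Let $(\eta_1,h_1)$ be the solution with $h_1(0)=1$ and $p_1(0)=0$. Gronwall's lemma gives $|h_1-1|+|p_1|/\mu\les\kappa$. Hence $L=\log h_1$ satisfies $L(0)=0$ and $\dot L=-2\beta+O(\mu)$, so that
\begin{equation}\label{Lbmo}
\|\dot L\|_{L^2(J)}^2\les\mu^2\sigma\les\mu,\qquad\int_I|\dot L-(\dot L)_I|\les\mu|I|\quad(I\subset J).
\end{equation}

Let $(\eta_2,h_2)$ be the solution with initial value $(1,0)$. Conservation of area gives $\eta_2h_1-\eta_1h_2=\Om/\Om(0)$. It follows that
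\[
\frac d{ds}\frac{h_2}{h_1}=-2\Om(0)\,e^{-2L}(1+\epsilon_2),\qquad 1+\epsilon_2=(1+\epsilon_1)\frac{\Om^2}{\Om(0)^2}.
\]
By \eqref{window}, $|\epsilon_2(s)|\les\mu A^{-1}(1+A|s|)^{1/2}$. Thus $h_2(s)=-2\Om(0)\,s\,(1+\hat q(s))$, where
\[
1+\hat q(s)=\frac1s\int_0^se^{L(s)-2L(t)}(1+\epsilon_2(t))\,dt .
\]
Expanding the exponential, we write $\hat q=q_1+q_2$ with
\[
q_1(s)=L(s)-\frac2s\int_0^sL,\qquad|q_2(s)|\les\Big|\int_0^s|\dot L|\Big|^2+\mu A^{-1}(1+A|s|)^{1/2}.
\]

By \eqref{Lbmo}, $|q_2(s)|\les\mu(|s|+A^{-1})$. By \eqref{Lbmo} and Hardy's inequality, $\int_{|s|>\alpha}|q_2|s^{-2}ds\les\mu(1+(A\alpha)^{-1})$.

The function $q_1$ does not change if we subtract a linear function $cs$ from $L$. So \eqref{Lbmo} gives $|q_1(s)|\les\mu|s|$. Furthermore, $q_1/s^2$ is the derivative of $s^{-2}\int_0^sL$, and hence
\begin{equation}\label{cancel}
\int_{\alpha<|s|<\alpha'}\frac{q_1(s)}{s^2}\,ds=\frac1{\alpha'^2}\int_{-\alpha'}^{\alpha'}L-\frac1{\alpha^2}\int_{-\alpha}^\alpha L .
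\end{equation}
Each term on the right is also unchanged by subtracting $cs$, so it is $O(\mu)$ by \eqref{Lbmo}. Thus $\hat q$ satisfies the bounds in \eqref{q1} and \eqref{q2}. In particular $|\hat q|\les\kappa$, so $|\hat q|\leq\frac12$.

Finally, apply this to the trajectories that start at time $0$ from the segment joining $Z'(0)$ to $Z(0)$. The difference $\theta-\theta'$ is the integral of $h_2$ along this segment, and the integral of $-2\Om(0)$ along it is $W$. So $q$ is an average of the functions $\hat q$ with respect to a probability measure, and it inherits their bounds.
\end{proof}

A \emph{local kernel} is a smooth function $k$ supported in $Q$ such that, for some $c_0\in\{0,1\}$,
\begin{equation}\label{class}
\big|\nabla^j\big(k-c_0\theta|w|_\delta^{-2}\big)\big|\les|w|_\delta^{-j-1/2}\qquad(|w|\leq10,\ 0\leq j\leq3).
\end{equation}
The functions $\Gamma$ and $\p_\theta\Gamma$, and their products with $e^{3y/2}$, are local kernels.

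\begin{lemma}\label{one}
In the setting of Lemma \ref{twist}, suppose that $|Y(s_0)|\leq2$. For every local kernel $k$ and every $g\in H_0^1(J)$,
\[
\Big|\int_J\p_\theta k(Z-Z')\,g\,ds\Big|\les\frac{\sigma\,g^*(s_0)}{(|W|\sigma+\delta)^2}.
\]
\end{lemma}

\begin{proof}
Since $|\p_\theta k|\les\delta^{-2}$, it suffices to prove the bound $W^{-2}\sigma^{-1}g^*(s_0)$. Take $s_0=0$ and extend $g$ by zero. Put
\[
Y_0=Y(0),\qquad\ell=(Y_0^2+\delta^2)^{1/2},\qquad w_0(s)=(Y_0,Ws).
\]
We have $|Y_0|\approx|W|/A$, so $|w_0|\approx|W|(|s|+A^{-1})$.

Lemma \ref{basic} gives $|\dot Y|\les\La|Z-Z'|$. With \eqref{q1} and Gronwall's lemma, this yields $|Y-Y_0|\les\La|s||w_0|$. Hence
\[
|Z-Z'-w_0|\les\mu(|s|+A^{-1})|w_0|\les\kappa|w_0| .
\]
Since $|\nabla^3k|\les|w|^{-4}$, Taylor's formula gives
\begin{equation}\label{taylor}
\p_\theta k(Z-Z')=\p_\theta k(w_0)+Ws\,q\,\p_\theta^2k(w_0)+(Y-Y_0)\,\p_y\p_\theta k(w_0)+O(\mu^2W^{-2}).
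\end{equation}
The last term contributes $O(\mu W^{-2}\|g\|_J)$ to the integral, because $\mu\sigma\leq1$.

Let $S=\{\ell<|\theta|<5\}$ and
\[
m(\theta)=\Big(\frac\ell{(|\theta|+\ell)^2}+|\theta|^{-1/2}\Big)\one_{|\theta|\leq5}.
\]
The function $m$ is even and nonincreasing in $|\theta|$, and $\int m\les1$. At the point $(Y_0,\theta)$ the principal part of $k$ is $c_0\theta/(\theta^2+\ell^2)$. This part is even in $y$, so its $y$-derivative carries a factor $Y_0$. Thus \eqref{class} gives, at that point,
\begin{equation}\label{m}
\Big|k-\frac{c_0\one_S}\theta\Big|\les m,\qquad
\Big|\theta\,\p_\theta^2k-\frac{2c_0\one_S}{\theta^2}\Big|\les\frac m{|\theta|+\ell},\qquad
|\p_y\p_\theta k|\les\frac m{(|\theta|+\ell)^2}.
\end{equation}

For the first term of \eqref{taylor}, integration by parts and \eqref{m} give
\[
\Big|\int\p_\theta k(w_0)\,g\,ds\Big|=\frac1{|W|}\Big|\int k(Y_0,Ws)\,\dot g\,ds\Big|\les W^{-2}\,\mathcal H\dot g(0).
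\]

For the second and third terms, note that with $\theta=Ws$,
\[
|q|\les\mu(|\theta|+\ell)/|W|,\qquad|Y-Y_0|\les\mu(|\theta|+\ell)^2/|W| .
\]
By \eqref{m}, these two terms together contribute
\[
\frac{2c_0}{W^2}\int_{Ws\in S}\frac{q(s)}{s^2}\,g(s)\,ds+O(\mu W^{-2}\|g\|_J).
\]
In the last integral $|s|\geq\ell/|W|\gtrsim1/A$, so $|q|\les\mu|s|$. Since $g$ vanishes on $\p J$,
\[
g(s)=g(0)\one_{|s|<\dd(0)}+O\big(|s|^{1/2}\|\dot g\|_{L^2}\big).
\]
We apply \eqref{q2} to the first part and integrate the second part absolutely. The integral is then $O(\mu\|g\|_J)$. Since $\mu\leq1/\sigma$, the lemma follows.
\end{proof}

Next we sum over the passing particles. Call a pair of trajectories \emph{relevant} if $Z-Z'$ meets $Q$ during $J$. Then $|Y|\leq2$ on $J$. A relevant pair is \emph{slow} if $\sigma\min(\Om,\Om')\leq1$ at the left endpoint of $J$. A relevant pair that is not slow is \emph{crossing} if $\theta=\theta'$ at some time $s_0\in J$, and \emph{non-crossing} otherwise. Under (H), the time $s_0$ is unique by \eqref{q1}.

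\begin{lemma}\label{sum}
Assume {\rm(H)}. There are measures $\nu_{Z,Z'}=\nu_{Z',Z}\geq0$ on $J$, invariant under a common shift of the angles by $2\pi$, with the following properties. Fix $Z$, and let $A$ be the value of $\Om$ at the left endpoint of $J$.

{\rm(a)} Let $k$ be a local kernel, let $g_1,g_2\in H^1(J)$ with $g_1g_2\in H^1_0(J)$, and put $\hat g_1=A^{-2}\Om^2g_1$. Then
\[
\Big|\int_J\Om^2\,\p_\theta k(Z-Z')\,g_1g_2\,ds\Big|\les\int_J\hat g_1^*\,g_2^*\,d\nu_{Z,Z'} .
\]

{\rm(b)} If $A\leq e^{C\La}$, then $\int\nu_{Z,Z'}\,dZ'\les\La\,ds/\sigma$ as measures on $J$.

\noindent For slow pairs, {\rm(H)} may be replaced by $\La\sigma\leq\kappa$.
\end{lemma}

\begin{proof}
Take $\nu=0$ for pairs that are not relevant. Put
\[
\Theta(s)=\Om\Om'\,|Z-Z'|_\delta^{-2}\,\one_Q(Z-Z'),
\]
so that $\Om^2|\p_\theta k(Z-Z')|\les\Theta$.

\emph{Slow pairs.} Take $d\nu=\Theta\,ds$. Then (a) is clear. Since $\Om'dZ'=dw'$, we have $\int\Theta\,dZ'\les A\La$. If $Z$ belongs to a slow pair, then $A\les1/\sigma$, and (b) follows.

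\emph{Crossing pairs.} Let $\nu$ be the point mass at $s_0$ with weight $(\Om\Om')(s_0)\,\sigma\,(|W|\sigma+\delta)^{-2}$. Then (a) follows from Lemmas \ref{one} and \ref{star}.

For (b), parametrize $Z'$ by $s_0$ and $y'=y'(s_0)$. The measure $dZ'$ is the flux through the moving ray $\{\theta'=\theta(s_0)\}$:
\[
dZ'=e^{2y'}\,|\dot\theta(s_0)-\dot\theta'(s_0)|\,dy'\,ds_0 .
\]
We have $|\dot\theta-\dot\theta'|(s_0)\leq|W|+C\La|Y(s_0)|\les|W|$ and $dy'\approx dW/A$. Hence $dZ'\les A^{-2}|W|\,dW\,ds_0$. Now (b) follows from
\[
\int_{|W|\les A}\frac{\sigma|W|\,dW}{(|W|\sigma+\delta)^2}\les\frac1\sigma\log\Big(2+\frac{A\sigma}\delta\Big)\les\frac\La\sigma .
\]

\emph{Non-crossing pairs.} Take
\[
d\nu=\Big(\int_J(\dd(t)/\sigma)^{1/2}\,\Theta(t)\,dt\Big)\frac{ds}\sigma .
\]
Then (a) holds because $|g_1g_2|(t)\leq(\dd(t)/\sigma)^{1/2}\|g_1\|_J\|g_2\|_J$.

For (b), fix $t$ in the interior of $J$ and $\vartheta\neq0$, and write $\dd=\dd(t)$. Consider the non-crossing $Z'$ with $\theta'(t)=\theta(t)+\vartheta$ and $|Y(t)|\leq1$. We claim that their heights $y'(t)$ lie in an interval of length $O(|\vartheta|/(A\dd))$.

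The claim is trivial if $|\vartheta|>A\dd/4$. Suppose that $0<\vartheta\leq A\dd/4$; negative $\vartheta$ is treated symmetrically. By \eqref{q1} and the intermediate value theorem, there are trajectories $Z_\pm$ with
\[
\theta_\pm(t\pm\dd)=\theta(t\pm\dd),\qquad\theta_\pm(t)=\theta(t)+\vartheta,\qquad|\Om_\pm-\Om|(t\pm\dd)\leq2\vartheta/\dd .
\]
A non-crossing $Z'$ as above satisfies $\theta'>\theta$ on $J$. Hence $\theta'(t\pm\dd)>\theta_\pm(t\pm\dd)$. Applying \eqref{q1} with crossing time $t$, we get $\Om_+(t)<\Om'(t)<\Om_-(t)$. Two more applications of \eqref{q1} give
\[
(\Om_--\Om_+)(t)\leq\frac2\dd(\theta_--\theta_+)(t+\dd)=\frac2\dd(\theta_--\theta)(t+\dd)\leq\frac{12\vartheta}\dd .
\]
This proves the claim.

It follows that the integral of $\Theta(t)$ over the non-crossing $Z'$ is at most
\[
CA\int_{|\vartheta|\leq5}\frac{|\vartheta|}{A\dd}\,\frac{d\vartheta}{\vartheta^2+\delta^2}\les\frac\La{\dd(t)} .
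\]
Since $\int_J(\sigma\dd(t))^{-1/2}dt\les1$, we obtain (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{osc}]
Suppose throughout that $\La\sigma\leq\kappa$.

\emph{The external field.} Put $F=\Om f$. Along a trajectory,
\[
\Om^2\p_\theta f=\frac d{ds}F(s,Z)-\p_tF-V\cdot\nabla F .
\]
We integrate by parts and use \eqref{ext2}. This gives the bound $C(1+\La^2\sigma)\|g\|_J\les\La\|g\|_J$.

\emph{Distant radii.} Let $\mathcal G^\flat$ be the part of $\mathcal G$ that comes from $G^\flat$, and put $k_1=\mathcal G^\flat/(1-e^{2y})$. By \eqref{kernel}, $|k_1|+|\nabla k_1|\les\min(e^{2y},e^{-y})$. Since $\Om-\Om'=\Om(1-e^{2Y})$,
\[
\Om\,\p_\theta\mathcal G^\flat(Z-Z')=\frac d{ds}k_1(Z-Z')-\big(V(s,Z)-V(s,Z')\big)\cdot\nabla k_1(Z-Z').
\]
For $g\in H^1_0(J)$, integration by parts gives
\[
\Big|\int_J\Om^2\p_\theta\mathcal G^\flat(Z-Z')\,g\,ds\Big|\les\Om\min(e^{2Y},e^{-Y})\|g\|_J ,
\]
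where the coefficient is evaluated at the left endpoint of $J$. This coefficient is at most $\Om'$, and $\int_E\Om'da'\les\La$. This gives (1) for $\mathcal G^\flat$. After multiplication by $e^{3Y/2}$, the coefficient is at most $\sqrt{\Om\Om'}e^{-|Y|/2}$. So (2) for $\mathcal G^\flat$ follows from \eqref{schur}.

\emph{Comparable radii, assuming {\rm(H)}.} The rest of $\mathcal G$ is the periodization of a local kernel, and so is its product with $e^{3y/2}$. We therefore sum over the lifts of $Z_{a'}$, which turns $da'$ into a restriction of $dZ'$. A relevant pair that contains a labelled trajectory has $A\leq e^{C\La}$, by Lemma \ref{basic}. Lemma \ref{sum} with $g_2=1$ now bounds the left side of (1) by
\[
C\La\sigma^{-1}\int_J\hat g^*\,ds\les\La\|g\|_J .
\]
For (2), use Lemma \ref{sum}(a), and apply the Cauchy--Schwarz inequality with respect to $d\nu\,da\,da'$. In each of the two factors, integrate first over the other particle. By the symmetry of $\nu$, Lemma \ref{sum}(b) applies to both factors, and Lemma \ref{star} gives (2).

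\emph{The induction.} Let $B(\sigma)$ be the least constant such that
\[
\Big|\int_I\Om^2\,\p_\theta f(s,Z)\,g\,ds\Big|\leq B(\sigma)\La\|g\|_I,\qquad f\in\{\psi,\p_\theta\psi\},
\]
for all trajectories, all $I\subset[0,1]$ with $|I|\leq\sigma$, and all $g\in H_0^1(I)$. Note that $\dot\Om=2\Om^2\p_\theta\psi$ and $\Om\,\p_\theta V^y=-\Om^2\p_\theta^2\psi$. By duality, the oscillation bounds in (H) hold with any $\mu\geq4B(\sigma)\La$.

We have shown that there is a constant $B_0\geq1$, independent of $\mu$, such that $B(\sigma)\leq B_0$ whenever (H) holds on all intervals of length at most $\sigma$. The same bound holds without (H) when $\sigma\leq e^{-C\La}$, since then all relevant pairs that contain a labelled trajectory are slow. A partition of unity gives $B(\sigma)\leq C_1B(\sigma/2)$, with an absolute constant $C_1\geq1$.

Set $\mu=4C_1B_0\La$ and $\tau=\kappa/\mu$. If $\sigma\leq\tau$ and $B(\sigma/2)\leq B_0$, then (H) holds on all intervals of length at most $\sigma$, and therefore $B(\sigma)\leq B_0$. By induction, (H) holds whenever $|J|\leq\tau$. This proves (1) and (2).
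\end{proof}

\section{Lagrangian method: \texorpdfstring{$\omega_0\in L^1\cap L^\infty$}{bounded vorticity}}\label{proof}

Let $(\omega,z)$ and $(\tilde\omega,\tilde z)$ be two solutions with the same data. By Lemma \ref{lagr} they are transported by area-preserving flows $X$ and $\tilde X$. Choose $0<\rho\leq1/10$ such that
\[
|z_i^0-z_j^0|\geq20\rho\quad(i\neq j),\qquad\pi\rho^2M\leq|\gamma_j|/2 .
\]
Let $D_j$ be the disc $B(z_j^0,\rho)$ for $j\geq1$, and let $D_0$ be the complement of these discs.

By \eqref{radial}, there is a small $T_0>0$ such that both solutions satisfy the following on $[0,T_0]$:
\begin{equation}\label{zones}
\begin{gathered}
|z_j-z_j^0|\leq\rho,\qquad|X-z_j|\geq\rho/2\quad(a\notin D_j),\\
|a-z_j^0|^2\leq|X-z_j|\leq\min\big(2\rho,|a-z_j^0|^{1/2}\big)\quad(a\in D_j).
\end{gathered}
\end{equation}
We take $\delta<\rho/8$. For $a\in D_j$ put $x=X-z_j$. Define
\[
u_j(t,\cdot)=\sum_{i\neq j}\gamma_iK(\cdot-z_i)+\int_{\R^2\setminus D_j}K(\cdot-X(t,a'))\,\omega_0(a')\,da',\qquad b_j(x)=u_j(z_j+x)-u_j(z_j).
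\]
Then
\begin{equation}\label{rel}
\dot x=\gamma_jK(x)+\int_{D_j}\big(K(x-x')-K(-x')\big)\omega_0(a')\,da'+b_j(x).
\end{equation}
The same notation with tildes is used for the second solution.

We measure the distance between the two solutions by
\begin{gather*}
\D=\D_0+\sum_{j\geq1}\big(\D_j+|z_j-\tilde z_j|\big),\\
\D_0=\|X-\tilde X\|_{L^2(D_0;|\omega_0|da)},\qquad\D_j=\big\||x|^{1/2}x-|\tilde x|^{1/2}\tilde x\big\|_{L^2(D_j)} .
\end{gather*}
The function $\D$ is bounded and continuous. We have $\big||x|^{1/2}x-|\tilde x|^{1/2}\tilde x\big|\gtrsim|x|^{1/2}|x-\tilde x|$ and $\int_{D_j}|x|^{-1}da\les1$. Hence
\begin{equation}\label{L1}
\int_{D_j}|x-\tilde x|\,da\les\D_j,\qquad\int_{\R^2}|X-\tilde X||\omega_0|\,da\les\D .
\end{equation}

Let $K_\delta$ be $K$ multiplied by a smooth radial cutoff at scale $\delta$, vanishing near $0$ and equal to $1$ for $|x|\geq\delta$. With $n_\delta(x)=(|x|+\delta)^{-2}$, we have
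\begin{equation}\label{Kd}
\|K-K_\delta\|_{L^1}\les\delta,\qquad|K_\delta(x)-K_\delta(x')|\les|x-x'|\big(n_\delta(x)+n_\delta(x')\big).
\end{equation}
Away from the vortices the classical estimate applies (compare \cite{MP94}).

\begin{lemma}\label{outer}
Fix $t\leq T_0$. Let $\mathfrak m\leq C\,da$ be a measure of mass $O(1)$ on a set $S\subset\R^2$. Let $F,\tilde F:S\to\R^2$ be area-preserving injections with $|F-z_i|\geq\rho/8$ and $|\tilde F-\tilde z_i|\geq\rho/8$ for all $i$. Then, for $f=u$ and for $f=u_j$,
\begin{equation}\label{outer1}
\|f(F)-\tilde f(\tilde F)\|_{L^2(\mathfrak m)}\les\delta+\La\big(\D+\|F-\tilde F\|_{L^2(\mathfrak m)}\big).
\end{equation}
Moreover,
\begin{equation}\label{outer2}
|u_j(z_j)-\tilde u_j(\tilde z_j)|\les\D,\qquad\big\||\tilde x|^{-3/2}(b_j-\tilde b_j)(\tilde x)\big\|_{L^2(D_j)}\les\delta+\La\D .
\end{equation}
\end{lemma}

\begin{proof}
The vortices, and the labels within $(\rho/16)^2$ of some $z_i^0$, stay at distance at least $\rho/16$ from $F$, and likewise for $\tilde F$. At such distances $K$ is Lipschitz, so their contribution is controlled by \eqref{L1}.

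The other labels stay at distance at least $(\rho/16)^4$ from all the vortices. On this set of labels, the norm of $X-\tilde X$ in $L^2(|\omega_0|da)$ is therefore $O(\D)$. For their contribution, replace $K$ by $K_\delta$ at a cost $O(\delta)$, and use \eqref{Kd}. The function $n_\delta$ is the sum of a bounded function and a function of $L^1$ norm $O(\La)$. So Young's inequality gives \eqref{outer1}.

For $|x|\leq\rho/8$, all the sources of $u_j$ are at distance at least $\rho/4$ from $z_j+x$, and likewise for $\tilde u_j$. Hence \eqref{L1} gives the first bound in \eqref{outer2}, and also $|(b_j-\tilde b_j)(x)|\les|x|\D$. This suffices for the labels with $|\tilde x|\leq\rho/8$. For the remaining labels in $D_j$, apply \eqref{outer1} with $F=z_j+\tilde x$ and $\tilde F=\tilde z_j+\tilde x$.
\end{proof}

In Steps 1 and 2 we fix $j\geq1$. After reflecting the plane and changing the unit of time, we may assume that $\gamma_j=2\pi$ and $T_0\leq1$. This affects only the constants.

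\medskip
{\bf Step 1.} A uniform tail estimate.

Let $b_j^\delta$ be defined like $b_j$, with $K_\delta$ in place of $K$ in the integral. On $|x|\leq4\rho$ it is smooth and divergence-free, and
\[
|b_j-b_j^\delta|\les\delta,\qquad|b_j^\delta|\les1,\qquad|\nabla_xb_j^\delta|+|\p_tb_j^\delta|\les\La .
\]
For the time derivative we used that $|\dot X|\les1+\sum_{i\neq j}|X-z_i|^{-1}$ outside $D_j$, and that the other vortices are far from $z_j+x$. On $|x|\leq\rho/4$ we have $b_j^\delta=b_j$, and there $|\nabla_xb_j|+|\p_t\nabla_xb_j|\les1$. Also $b_j(0)=0$.

Let $\psi^e$ be the stream function of $b_j^\delta$ that vanishes at $0$, multiplied by a cutoff equal to $1$ on $|x|\leq3\rho$ and supported in $|x|<4\rho$. Extend it to be constant in time after $T_0$. Then \eqref{ext} holds.

Let $E=\{\delta<|a-z_j^0|<\rho\}$, and write the truncated system \eqref{trunc} as $\dot Z=\mathcal F(t,Z)$. We use this one system for both solutions. On $E$ write $x=e^{Z}$ and $\tilde x=e^{\tilde Z}$, with $Z(0)=\tilde Z(0)$ and with angles continuous in time. By \eqref{zones}, $Z(t)$ and $\tilde Z(t)$ are admissible states. They are $C^1$ curves in $L^\infty(E;\R^2)$, because $u$ and $\tilde u$ are uniformly continuous on compact sets that avoid their vortices. We claim that the residuals $R=\dot Z-\mathcal F(t,Z)$ and $\tilde R=\dot{\tilde Z}-\mathcal F(t,\tilde Z)$ satisfy
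\begin{equation}\label{tail}
\|e^{-y/2}R\|_{L^2(E)}\les\delta^{1/2},\qquad\|e^{-\tilde y/2}\tilde R\|_{L^2(E)}\les\delta^{1/2}+\La\D .
\end{equation}

Indeed, by \eqref{rel}, $R$ has three parts. The first comes from $G-G_\delta$, and is $O(\delta)$ pointwise by \eqref{kernel}. The second comes from $b_j-b_j^\delta$. It vanishes for $|x|\leq\rho/4$, and is also $O(\delta)$. Since $\|e^{-y/2}\|_{L^2(E)}\les1$, both parts are acceptable.

The third part comes from the discarded labels $D_j\setminus E$. After multiplication by $e^{-y/2}$, it is bounded by
\[
C\int_{D_j\setminus E}\sqrt{\Om\Om'}\,e^{-3Y/2}|\nabla G(Z-Z')|\;|x'|^{-1/2}\,da' .
\]
The function $e^{-3y/2}|\nabla G|$ is integrable on the cylinder. The proof of \eqref{schur} bounds the $L^2$ norm of this expression by
\[
C\Big(\int_{D_j\setminus E}|x'|^{-1}da'\Big)^{1/2}\les\delta^{1/2},
\]
because the discarded particles occupy a set of area $\pi\delta^2$.

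The residual $\tilde R$ has the same three parts, and one more of size $|\tilde x|^{-1}|(b_j-\tilde b_j)(\tilde x)|$. This part is controlled by \eqref{outer2}, and \eqref{tail} follows.

\medskip
{\bf Step 2.} A Lagrangian difference estimate near a vortex.

We use the following bound for the linearized system. In it, $\|\cdot\|$ is the norm of $L^2(E)$.

\begin{prop}\label{linear}
Let $\xi\in C^1([0,1];L^\infty(E;\R^2))$ solve the linearization of \eqref{trunc} along a truncated flow. There is a constant $C_*$ such that, for all $\lambda\geq C_*\La$,
\[
\int_0^1e^{-2\lambda t}\|e^{3y/2}\xi(t)\|^2\,dt\les\lambda^{-1}\|e^{-y/2}\xi(0)\|^2 .
\]
\end{prop}

We first draw the consequence that we need. Let $\Phi_{t,s}$ be the solution operator of the truncated system, and put $Z^s(t)=\Phi_{t,s}Z(s)$. This is a path from $\Phi_{t,0}Z(0)$ to $Z(t)$. By Alekseev's formula \cite{Al61}, which is the chain rule,
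\[
\p_sZ^s(t)=D\Phi_{t,s}(Z(s))\,R(s).
\]
So, as a function of $t$, $\p_sZ^s$ solves the linearization along the truncated flow $Z^s$, with value $R(s)$ at time $s$.

Let $\Pi(Z)=e^{y/2}e^Z=|x|^{1/2}x$ and $\mathcal N(t,s)=\|e^{3y^s(t)/2}\p_sZ^s(t)\|$. Then
\[
\|\Pi(Z(t))-\Pi(\Phi_{t,0}Z(0))\|\les\int_0^t\mathcal N(t,s)\,ds .
\]
For a function of time, write $|f|_\lambda=\|e^{-\lambda t}f\|_{L^2(0,T_0)}$. Let $\lambda\geq2C_*\La$. The Cauchy--Schwarz inequality gives
\[
e^{-2\lambda t}\Big(\int_0^t\mathcal N(t,s)\,ds\Big)^2\leq\frac1\lambda\int_0^te^{-2\lambda s}e^{-\lambda(t-s)}\mathcal N(t,s)^2\,ds .
\]
We integrate in $t$ and apply Proposition \ref{linear}, with initial time $s$ and with $\lambda/2$ in place of $\lambda$. This yields
\[
\big|\,\|\Pi(Z(t))-\Pi(\Phi_{t,0}Z(0))\|\,\big|_\lambda\les\lambda^{-1}\big|\,\|e^{-y/2}R\|\,\big|_\lambda .
\]
The same estimate holds for $\tilde Z$, with the same reference flow $\Phi_{t,0}Z(0)$. The labels in $D_j\setminus E$ contribute $O(\delta)$ to $\D_j$. By \eqref{tail}, we conclude that
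\begin{equation}\label{Dj}
|\D_j|_\lambda\les\delta^{1/2}+\frac\La\lambda|\D|_\lambda\qquad(\lambda\geq C\La).
\end{equation}

\begin{proof}[Proof of Proposition \ref{linear}]
All kernels below are evaluated at $Z_a-Z_{a'}$, and we write $\omega_0'=\omega_0(a')$. The linearized system is
\[
\dot\xi=-2\Om\,\xi^ye_\theta+\mathcal L\xi,\qquad
\mathcal L\xi=(\xi\cdot\nabla)V-\frac\Om{2\pi}\int_E(\xi'\cdot\nabla)\nabla^\perp G_\delta\;\omega_0'\,da' .
\]
For a scalar $h$ we split $\mathcal L(he_\theta)=\mathcal M_1h+(\mathcal M_2h)e_\theta$, where
\begin{align*}
\mathcal M_1h&=h\,\Om\,\p_\theta\nabla^\perp\psi^e+\frac\Om{2\pi}\int_E(h-h')\,\p_\theta\big(-\p_\theta G_\delta,\ \p_yG^\flat\big)\,\omega_0'\,da',\\
\mathcal M_2h&=\frac\Om{2\pi}\int_E(h-h')\,\p_\theta\p_yG^\sharp\;\omega_0'\,da' .
\end{align*}
Then $\xi=\zeta+he_\theta$, where $(h,\zeta)$ solves
\[
\dot h=-2\Om\zeta^y+\mathcal M_2h,\qquad\dot\zeta=\mathcal L\zeta+\mathcal M_1h,\qquad h(0)=0,\quad\zeta(0)=\xi(0).
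\]

Introduce the weighted unknowns $H=e^{3y/2}h$ and $P=e^{-y/2}\zeta$. In terms of $P$, the nonlocal part of $\mathcal L$ has a kernel bounded by $C\sqrt{\Om\Om'}\,e^{-3Y/2}|\nabla^2G_\delta|$. By \eqref{kernel}, the function $e^{-3y/2}|\nabla^2G_\delta|$ has $L^1$ norm $O(\La)$; it decays like $e^{-|y|/2}$ in both directions. The operator $\mathcal M_2$ involves only $|Y|\leq1$. Since $|\dot y|\les\La$, Lemma \ref{basic} gives
\begin{equation}\label{HP}
\|\dot H\|\les\|P\|+\La\|H\|,\qquad\|\dot P-\mathcal MH\|\les\La\|P\|,
\end{equation}
where
\[
\mathcal MH=H\,\Om^2\p_\theta\nabla^\perp\psi^e+\frac{\Om^2}{2\pi}\int_E\big(H-e^{3Y/2}H'\big)\,\p_\theta\big(-\p_\theta G_\delta,\ \p_yG^\flat\big)\,\omega_0'\,da' .
\]

Put
\[
\mathcal E^2=\int_0^1e^{-2\lambda t}\|P\|^2dt,\qquad\Psi(t)=\int_t^1e^{-2\lambda s}P(s)\,ds .
\]
We use \eqref{HP}, the condition $H(0)=0$, and Young's inequality in time. For $C_*$ large, they give
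\begin{equation}\label{weights}
\lambda\|e^{-\lambda t}H\|_{L^2_{t,a}}+\|e^{-\lambda t}\dot H\|_{L^2_{t,a}}+\lambda\|e^{\lambda t}\Psi\|_{L^2_{t,a}}+\|e^{\lambda t}\dot\Psi\|_{L^2_{t,a}}+\lambda^{1/2}\|\Psi(0)\|\les\mathcal E .
\end{equation}
Integrating by parts, we obtain
\[
\mathcal E^2=\langle P(0),\Psi(0)\rangle+\int_0^1\langle\dot P,\Psi\rangle\,dt
\leq C\lambda^{-1/2}\|P(0)\|\,\mathcal E+C\frac\La\lambda\mathcal E^2+\int_0^1\langle\mathcal MH,\Psi\rangle\,dt .
\]

To estimate the last term, take a smooth partition of unity $(\chi_n)$ on $[0,1]$ with $|\dot\chi_n|\les\lambda$. We require that the supports be intervals $J_n$ with bounded overlap and $|J_n|\approx\lambda^{-1}$. For $C_*$ large, $|J_n|\leq\tau$. Since $H(0)=0$ and $\Psi(1)=0$, each product $\chi_n\Psi(a)H(a')$ vanishes at both ends of $J_n$. So both parts of Proposition \ref{osc} apply, and
\[
\Big|\int_{J_n}\langle\mathcal MH,\chi_n\Psi\rangle\,dt\Big|\les\La\,\big\|\|\Psi\|_{J_n}\big\|\;\big\|\|H\|_{J_n}\big\| .
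\]
On $J_n$ the weight $e^{\lambda t}$ is constant up to a bounded factor, and
\[
\|g\|_{J_n}^2\les\lambda^{-1}\int_{J_n}\big(\lambda^2|g|^2+|\dot g|^2\big)\,dt .
\]
By the Cauchy--Schwarz inequality and \eqref{weights}, the sum over $n$ is $O(\La\lambda^{-1}\mathcal E^2)$. For $C_*$ large we conclude that $\mathcal E\les\lambda^{-1/2}\|P(0)\|$.

Finally, $e^{3y/2}|\xi|\leq|H|+e^{2y}|P|$ and $y\leq C$. The proposition follows from \eqref{weights}.
\end{proof}

{\bf Step 3.} Difference estimates for the remaining particles and for the vortices.

We apply \eqref{outer1} with $F=X$, $\tilde F=\tilde X$ and $\mathfrak m=\one_{D_0}|\omega_0|\,da$. This gives
\begin{equation}\label{D0}
\D_0(t)\les\int_0^t(\delta+\La\D)\,ds .
\end{equation}

For the vortex $z_j$ we use the balance of momentum, which removes its singular interaction with the nearby fluid. Let $m_j=\int_{D_j}\omega_0\,da$, so that $|\gamma_j+m_j|\geq|\gamma_j|/2$. Since $K$ is odd,
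\[
\frac d{dt}\Big[(\gamma_j+m_j)z_j+\int_{D_j}x\,\omega_0\,da\Big]=(\gamma_j+m_j)\,u_j(z_j)+\int_{D_j}b_j(x)\,\omega_0\,da .
\]
Subtract the same identity for the second solution. We have $|b_j(x)-b_j(\tilde x)|\les\delta+\La|x-\tilde x|$, by the bounds on $b_j^\delta$ in Step 1. Together with \eqref{L1} and \eqref{outer2}, this gives
\begin{equation}\label{zj}
|z_j-\tilde z_j|(t)\les\D_j(t)+\int_0^t(\delta+\La\D)\,ds .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
(i) We have $|\int_0^tf|_\lambda\leq\lambda^{-1}|f|_\lambda$. Hence \eqref{Dj}, \eqref{D0} and \eqref{zj} give
\[
|\D|_\lambda\les\delta^{1/2}+\frac\La\lambda|\D|_\lambda\qquad(\lambda\geq C\La).
\]
Take $\lambda=C_2\La$, with $C_2$ large enough to absorb the last term. Let $T_1=\min(T_0,1/(4C_2))$, which does not depend on $\delta$. Then
\[
\|\D\|_{L^2(0,T_1)}\les e^{C_2\La T_1}\delta^{1/2}\leq\delta^{1/4}.
\]
Letting $\delta\to0$, we find that $\D=0$ on $[0,T_1]$. Thus $z=\tilde z$, and $X=\tilde X$ almost everywhere with respect to $|\omega_0|\,da$. Hence $\omega=\tilde\omega$ on $[0,T_1]$.

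The time $T_1$ depends only on $M$, $N$, the circulations, and a lower bound for the distances between the vortices. The quantity $M$ is conserved, and the distances are bounded below on $[0,T]$. So finitely many repetitions prove uniqueness on $[0,T]$.

(ii) The fields $v^n$ are uniformly bounded. Hence the vortices $z^n$ stay uniformly separated on an interval $[0,T_2]$ for all large $n$. Here $T_2$ depends only on the bounds for the vorticities, the circulations, and the separation of $z$ on $[0,T]$. On this interval the $z^n$ are uniformly Lipschitz. The $\omega^n$ are bounded in $L^1\cap L^\infty$, and they are equicontinuous in time as distributions, because $u^n(t)$ is bounded in $L^1_{\rm loc}$.

Along a subsequence, $z^n$ converges uniformly and $\omega^n$ converges weakly in $L^2$, uniformly in time. Then $v^n$ converges locally uniformly, and $K(\cdot-z_j^n)$ converges in $L^1_{\rm loc}$. So the limit is a solution with data $(\omega_0,z(0))$. By (i) it equals $(\omega,z)$, and the whole sequence converges.

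Let $t_n\to t$ in $[0,T_2]$. For $p=1,2$, Lemma \ref{lagr} gives
\[
\|\omega^n(t_n)\|_{L^p}=\|\omega_0^n\|_{L^p}\to\|\omega(t)\|_{L^p}.
\]
The case $p=2$ turns the weak convergence of $\omega^n(t_n)$ into strong convergence in $L^2$. The case $p=1$ and Scheff\'e's lemma then give convergence in $L^1$. Applied to a constant sequence, the same argument shows that solutions belong to $C([0,T];L^1)$. Hence $\omega^n\to\omega$ in $C([0,T_2];L^1)$, and by interpolation in $C([0,T_2];L^p)$ for every finite $p$. Finitely many repetitions complete the proof.
\end{proof}

\appendix

\section{The Lagrangian representation}

The following fact is known; see \cite{MP91,LM09}. We recall a short proof, so that Theorem \ref{main} visibly covers all solutions in the sense of Definition \ref{def}.

\begin{lemma}\label{lagr}
Let $(\omega,z)$ be a solution on $[0,T]$. For $a\notin\{z_1^0,\dots,z_N^0\}$, the equation $\dot X=u(t,X)$, $X(0)=a$, has a unique solution on $[0,T]$, and this solution never meets a vortex. The maps $X(t,\cdot)$ are area-preserving homeomorphisms between the punctured planes, and $\omega(t,X(t,a))=\omega_0(a)$ for almost every $a$.
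\end{lemma}

\begin{proof}
The field $v$ is bounded, continuous in $(t,x)$, and log-Lipschitz in $x$. So $u$ is divergence-free and locally log-Lipschitz away from the vortices. Since $K(x)\cdot x=0$, the distance $r=|X-z_j|$ satisfies
\begin{equation}\label{radial}
|\dot r|\les r\log(1/r)
\end{equation}
as long as $r\leq1/2$ and $X$ is at a fixed positive distance from the other vortices. Hence no trajectory reaches a vortex in finite time, forward or backward. This gives the flow and its properties.

Let $u^\varepsilon$ be a spatial mollification of $u$. Fix a time $t_1$ and a smooth function $\phi_1$ with compact support avoiding the points $z_j(t_1)$. Let $\phi^\varepsilon$ be transported by $u^\varepsilon$, with $\phi^\varepsilon(t_1)=\phi_1$. For small $\varepsilon$, its support stays in a fixed compact set that avoids the paths of the vortices. On this set
\[
|u-u^\varepsilon|\leq C_{\phi_1}\varepsilon\log(1/\varepsilon),\qquad|\nabla\phi^\varepsilon(t)|\leq C_{\phi_1}\varepsilon^{-C|t-t_1|},
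\]
where $C$ depends only on the norm of $\omega$ in $L^\infty(0,T;L^1\cap L^\infty)$. Test the first equation of \eqref{VW} with $\phi^\varepsilon$, and let $\varepsilon\to0$. This shows that $\omega$ is transported by $X$ on every time interval of length less than $1/C$, and hence on $[0,T]$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{LM09} Lacave, C., Miot, E.: Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex. SIAM J. Math. Anal. {\bf 41}, 1138--1163 (2009).
\end{thebibliography}

\end{document}
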